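\documentclass[a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[british]{babel}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\rel}{\mathrm{rel}}
\DeclareMathOperator{\Ex}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\newtheorem{assu}{Assumption}

\title{Lifting the Gibbs sampler: square-root acceleration without loss in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

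\begin{document}
\maketitle

\begin{abstract}
We construct a non-reversible Markov process that changes one position coordinate at a time, can be simulated exactly, and accelerates Gibbs sampling by a square root. For every strongly log-concave measure on $\R^d$ with coordinate-wise condition number $\kappa$, it reaches relative entropy $\eps$ from a cold start after $O(d\sqrt\kappa\log(d\kappa/\eps))$ expected coordinate updates. This is the complexity of accelerated coordinate descent, and no lift of the Gibbs sampler can improve on the order $d\sqrt\kappa$. For regression models and Markov random fields, the total running time is that of $\sqrt\kappa$ gradient evaluations up to logarithmic factors. The result extends to non-convex potentials under a logarithmic Sobolev inequality.
\end{abstract}

\section{Introduction}

Lifts were introduced in \cite{DHN,CLP} in order to make Markov chain Monte Carlo methods faster by replacing diffusive with ballistic motion. For idealised dynamics in continuous time, this mechanism is by now well understood. Eberle and L\"orler \cite{EL} showed that a second-order lift of a reversible diffusion can reduce the relaxation time at most to its square root. For convex potentials, Langevin dynamics and randomised Hamiltonian Monte Carlo achieve this order with dimension-free constants, both in $L^2$ \cite{CLW,LW,EL} and in relative entropy \cite{Lu,LiLu,MW,MSWW}. However, these processes cannot be simulated exactly, and part of the gain is lost when they are discretised. The purpose of this paper is to construct a lift for which the full speed-up survives when one counts operations instead of time.

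We first recall what is known. Let $\mu\propto e^{-U}$ be a probability measure on $\R^d$ such that $\nabla^2U\succeq mI_d$ and $\partial_i^2U\le L$ for all $i$. The \emph{coordinate-wise condition number} $\kappa=L/m$ is at most the usual condition number, and it can be smaller by a factor of order $d$. Up to logarithms, random coordinate descent minimises $U$ in $d\kappa$ steps and its accelerated version in $d\sqrt\kappa$ steps \cite{Nesterov,LeeSidford}. Ascolani, Lavenant and Zanella \cite{ALZ} proved the sampling counterpart of the first bound: the random scan Gibbs sampler mixes in $d\kappa$ steps. To our knowledge, no counterpart of the second bound is known for general $U$. For Gaussian measures, Gibbs samplers can be accelerated by overrelaxation and by polynomial methods \cite{Adler,FoxParker}, but the analysis relies on linearity. The zig-zag process remains diffusive for anisotropic targets \cite{BKR}, and the rate of the bouncy particle sampler deteriorates with the dimension \cite{LW}.

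For methods based on full gradients, a sublinear and even square-root dependence on the usual condition number has recently been established \cite{ACZ,CCRZ,CCLZ,BR1,BR2}. The bounds that we are aware of contain an additional power of $d$. At a fixed condition number, $d^{o(1)}$ gradient queries suffice if the computation between queries is unrestricted \cite{OpenAI}, whereas a polylogarithmic number of queries does not suffice \cite{ZS}.

The difficulty is already visible for the centred Gaussian measure on $\R^2$ with precision matrix
\begin{equation}\label{eq:ridge}
\begin{pmatrix}1&1-1/\kappa\\1-1/\kappa&1\end{pmatrix}.
\end{equation}
It is concentrated on a ridge of length $\sqrt\kappa$ in the direction $e=(1,-1)/\sqrt2$. Both partial derivatives of $U$ are typically of order one, but they nearly cancel in $e\cdot\nabla U(x)=e\cdot x/\kappa$. Under Newton's equation $\diff V_t=-\nabla U(X_t)\diff t$, the momentum along the ridge therefore persists for a time of order $\sqrt\kappa$. A method that flips or kicks the components of the velocity separately, at random times of order one, loses this cancellation.

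We therefore keep Newton's equation and modify the equation $\diff X_t=V_t\diff t$ instead. Let $p$ be a smooth positive probability density on $\R$ and let $g=-p'/p$. If a point jumps from $x$ to $s$ at rate $(v(g(s)-g(x)))_+\,p(s)\diff s$, then under $p$, the net flux into $s$ is
\begin{equation}\label{eq:flux}
p(s)\int v\,(g(s)-g(x))\,p(x)\diff x=-v\,p'(s)\,.
\end{equation}
Thus the jumps act on $p$ exactly like transport with velocity $v$. Applied to each coordinate, this produces a position that is piecewise constant, so that Newton's equation can be integrated without error. In order to analyse such a process, we couple the position to an auxiliary variable that does move continuously with velocity $V_t$.

The process is defined in Section~\ref{sec:process}. In Section~\ref{sec:lower} we show that lifts of the Gibbs sampler need at least order $d\sqrt\kappa$ updates. Section~\ref{sec:upper} contains the main estimate, Theorem~\ref{thm:main}. It states that for convex $U$, the process converges at a rate of order $\sqrt m$, both in $L^2$ and in relative entropy. In Section~\ref{sec:cost} we deduce that
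\[
O\big(d\sqrt\kappa\,\log(d\kappa/\eps)\big)
\]
coordinate updates suffice from a cold start (Theorem~\ref{thm:updates}). If $\nabla^2U\succeq-KI_d$ and $m$ is a logarithmic Sobolev constant, the same bound holds with an additional factor $\max(1,K/m)^{1/2}$. Finally, we show that for regression models and Markov random fields, an update costs as much as a Gibbs update up to logarithmic factors (Theorem~\ref{thm:time}). This last step uses the structure of the model. We make no claim about the number of queries to a black-box potential.

Several ingredients come from earlier work. The Gaussian auxiliary variable is that of the proximal sampler \cite{LST}, which is combined with non-reversible dynamics in \cite{CCLZ}. Processes with jumping positions and continuous momenta are studied on discrete spaces in \cite{BGZ}. Our proof follows the space-time approach to hypocoercivity \cite{AAMN,CLW,EL}, with the divergence lemma replaced by a Brenier map. The use of this map for sharp entropy estimates is due to Lu \cite{Lu}, see also \cite{LiLu,MW,MSWW}. The use of triangular maps for Gibbs updates is due to \cite{ALZ}. The main new points are the construction of the process and Lemma~\ref{lem:subgradient}, which shows that the entropy dissipated by Gibbs updates pays for the error in the force.

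\section{A lifted Gibbs sampler}\label{sec:process}

Throughout, $\mu(\diff x)\propto e^{-U(x)}\diff x$ is a probability measure on $\R^d$, $\N=\N(0,I_d)$, and $H(\cdot\,|\,\cdot)$ denotes relative entropy.

\begin{assu}\label{ass:U}\mbox{}
\begin{enumerate}[(i)]
\item The potential $U$ is $C^2$, and there are constants $K\ge0$ and $L_1,\dots,L_d\ge4K$ such that $\nabla^2U\succeq-KI_d$ and $\partial_i^2U\le L_i$ for all $i$.
\item There is $m>0$ such that $\Var_\mu(f)\le\frac1m\int|\nabla f|^2\diff\mu$ for all $f\in H^1(\mu)$.
\end{enumerate}
\end{assu}

The condition $L_i\ge4K$ can always be met by increasing $L_i$. For statements in relative entropy, we assume in addition the logarithmic Sobolev inequality
\begin{equation}\label{eq:LSI}
H(f\mu\,|\,\mu)\le\frac1{2m}\int\frac{|\nabla f|^2}{f}\diff\mu\qquad\text{for all smooth probability densities }f.
\end{equation}
Both inequalities hold, and $K=0$, if $\nabla^2U\succeq mI_d$ \cite{BGL}. By (i), $\nabla^2U$ is bounded. Integration by parts and the Cauchy--Schwarz inequality give $1\le\Var_\mu(x_i)\int\partial_i^2U\diff\mu$, and hence $m\le L_i$. We set
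\begin{equation}\label{eq:constants}
L=\max_iL_i\,,\qquad\kappa=\frac Lm\,,\qquad\lambda=\max(m,K)\,,\qquad\gamma=\sqrt\lambda\,,\qquad T=\frac{2\pi}{\sqrt m}\,.
\end{equation}
In particular, $\gamma\le\sqrt{L_i}$ for all $i$.

Let $|z|_L^2=\sum_iL_iz_i^2$, and consider the probability measure
\[
\hat\mu(\diff x\diff y\diff v)\propto\exp\big({-W(x,y)}-\tfrac12|v|^2\big)\diff x\diff y\diff v\,,\qquad W(x,y)=U(x)+\tfrac12|x-y|_L^2\,,
\]
on $\R^{3d}$. Under $\hat\mu$, the variables $x$, $y-x$ and $v$ are independent, $x$ has law $\mu$, and the other two are Gaussian. We denote by $p_i$ the conditional density of $x_i$ given all other variables, and we set $g_i=-p_i'/p_i$. The dependence on the other variables is suppressed in the notation. Then
\begin{equation}\label{eq:gi}
g_i(x_i)=\partial_iU(x)+L_i(x_i-y_i)\,,\qquad\tfrac34L_i\le g_i'\le2L_i\,,\qquad\int g_i\,p_i\diff s=0\,.
\end{equation}
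The upper bound on $g_i'$ implies
\begin{equation}\label{eq:shift}
p_i(s-h)\ge p_i(s)\exp\big(hg_i(s)-L_ih^2\big)\qquad\text{for all }s,h\in\R\,.
\end{equation}
Thus $\int e^{hg_i}p_i\diff s\le e^{L_ih^2}$, and averaging over $h\sim\N(0,1/(4L_i))$ yields
\begin{equation}\label{eq:subgauss}
\int\exp\big(g_i^2/(8L_i)\big)\,p_i\diff s\le\sqrt2\,.
\end{equation}

\begin{defi}[Lifted Gibbs sampler]\label{def:process}
The \emph{lifted Gibbs sampler} is the piecewise deterministic Markov process $(X_t,Y_t,V_t)_{t\ge0}$ on $\R^{3d}$ with the following dynamics.
\begin{enumerate}[(i)]
\item Between jumps, $X_t$ is constant, $\diff Y_t=V_t\diff t$ and $\diff V_t=-\nabla U(X_t)\diff t$.
\item In the state $(x,y,v)$, each coordinate $x_i$ jumps to a new value $s$ at rate
\begin{equation}\label{eq:rates}
q_i(s)\diff s=\Big(\sqrt{L_i}+\big(v_i\,(g_i(s)-g_i(x_i))\big)_+\Big)\,p_i(s)\diff s\,.
\end{equation}
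\item At rate $\gamma$, the velocity is replaced by an independent sample from $\N$.
\end{enumerate}
Its transition semigroup is denoted by $(\hat P_t)_{t\ge0}$.
\end{defi}

The first term in \eqref{eq:rates} describes Gibbs updates. We write $\Pi_i$ for the corresponding Markov kernel, and $\Pi_v$ for the kernel that refreshes the velocity. Since $g_i$ is increasing, the second term describes jumps in the direction of $v_i$, which we call \emph{transport jumps}. Let $(\hat P^0_t)_{t\ge0}$ be the transition semigroup of the process that consists only of the motion (i) and the transport jumps.

\begin{lemm}[Invariance]\label{lem:invariance}
Both processes are non-explosive for $\hat\mu$-almost every initial state, and both leave $\hat\mu$ invariant.
\end{lemm}
\begin{proof}
The kernels $\Pi_i$ and $\Pi_v$ preserve $\hat\mu$ and are applied at constant rates, so it suffices to consider $\hat P^0$. We identify $\hat\mu$ with its density. Let $\alpha(z)$ be the total rate of transport jumps out of $z=(x,y,v)$, and let $\alpha^*(z)\hat\mu(z)$ be the density of the flux of transport jumps into $z$ under $\hat\mu$. As in \eqref{eq:flux},
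\[
\alpha^*(z)-\alpha(z)=\sum_iv_i\,g_i(x_i)\,.
\]
By \eqref{eq:gi}, this is also the derivative of $\log\hat\mu$ along the flow $(\Theta_t)$ in (i). Hence, with $E_t(z)=\exp(-\int_0^t\alpha(\Theta_{-s}z)\diff s)$, differentiating $\hat\mu(\Theta_{-t}z)E_t(z)$ in $t$ gives
\[
\hat\mu(z)=\hat\mu(\Theta_{-t}z)E_t(z)+\int_0^t(\alpha^*\hat\mu)(\Theta_{-s}z)\,E_s(z)\diff s\,.
\]
Since the flow preserves volume, this says that $\hat\mu$ solves the integrated forward equation. The density of the process killed at its explosion time is the minimal non-negative solution of this equation, as one sees by expanding in the number of jumps. Therefore $\hat\mu\hat P_t^0\le\hat\mu$. The expected number of jumps up to time $t$ is then at most $t\int\alpha\diff\hat\mu$, which is finite by \eqref{eq:subgauss}. Thus there is no explosion, and $\hat\mu\hat P^0_t=\hat\mu$.
\end{proof}

The $y$-marginal of $\hat\mu$ and the conditional law of $x$ given $y$ are
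\[
\nu(\diff y)\propto e^{-\Phi(y)}\diff y\,,\qquad\mu_y(\diff x)=e^{\Phi(y)-W(x,y)}\diff x\,,\qquad\text{where }\Phi(y)=-\log\int e^{-W(x,y)}\diff x\,.
\]
The measure $\nu$ is the convolution of $\mu$ with a Gaussian measure of covariance at most $m^{-1}I_d$. The inverse constants in the Poincar\'e and logarithmic Sobolev inequalities are subadditive under convolution \cite{Chafai}. Hence $\nu$ satisfies either inequality with constant $m/2$ if $\mu$ satisfies it with constant $m$.

\begin{rema}[Lift properties]\label{rem:lift}\mbox{}
\begin{enumerate}[(i)]
\item The average of \eqref{eq:rates} over $v\sim\N$ is $(\sqrt{L_i}+|g_i(s)-g_i(x_i)|/\sqrt{2\pi})\,p_i(s)$, which satisfies detailed balance for every $y$. With respect to the projection on $x$, the process is therefore a first-order lift \cite{CLP,EL} of a reversible single-site dynamics for $\mu$.
\item The generator maps a function $f(y)$ with $f\in C_0^\infty(\R^d)$ to $v\cdot\nabla f(y)$. With respect to the projection on $y$, the process is therefore a second-order lift \cite{EL} of the overdamped Langevin diffusion for $\nu$.
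\end{enumerate}
\end{rema}

\section{Lower bounds for single-site dynamics}\label{sec:lower}

As in \cite{EL}, the relaxation time $t_\rel$ of a Markov semigroup is the infimum of all times at which its operator norm on the mean-zero functions in $L^2$ is at most $1/e$. The following elementary bound identifies the complexity that one can hope for.

\begin{lemm}\label{lem:lower}
Let $d$ be even, and let $\mu$ be the product of $d/2$ centred Gaussian measures with precision matrix \eqref{eq:ridge}, so that $L=1$ and $m=1/\kappa$. Consider a stationary Markov process with a component $X_t\sim\mu$ that moves only by jumps of single coordinates. Let $R$ be the expected number of jumps per unit time, and let $\ell_1$ and $\ell_2$ be the first and second moments of their length. Then
\[
R\,t_\rel\ge\frac{d\sqrt\kappa}{4\ell_1}\,.
\]
If the process is reversible, then $R\,t_\rel\ge2d\kappa/\ell_2$.
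\end{lemm}
\begin{proof}
Every coordinate has variance $\varsigma^2=\kappa^2/(2\kappa-1)\ge\kappa/2$. For $t>t_\rel$,
\[
R\ell_1t\ge\sum_i\Ex|X_{t,i}-X_{0,i}|\ge\sum_i\Ex\big[\sgn(X_{0,i})(X_{0,i}-X_{t,i})\big]\ge d\varsigma\big(\sqrt{2/\pi}-e^{-1}\big)\ge\frac{d\sqrt\kappa}4\,.
\]
In the reversible case, $t_\rel$ is the inverse of the spectral gap. The function $\sum_i(-1)^ix_i$ has variance $d\kappa$ and Dirichlet energy $R\ell_2/2$, which gives the second claim.
\end{proof}

The numbers $R$ and $\ell_1$ do not change under first-order lifting. In this example, $\ell_1=2/\sqrt\pi$ for the Gibbs sampler, so each of its lifts needs at least order $d\sqrt\kappa$ updates to relax.

\section{Upper bounds in $L^2$ and in relative entropy}\label{sec:upper}

We now suppose that Assumption~\ref{ass:U} holds. Fix an initial law $\eta$ with $H(\eta\,|\,\hat\mu)<\infty$, let $\eta_t=\eta\hat P_t$, and set
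\[
H(t)=H(\eta_t\,|\,\hat\mu)\,,\qquad H_i(t)=H(t)-H(\eta_t\Pi_i\,|\,\hat\mu)\,,\qquad H_v(t)=H(t)-H(\eta_t\Pi_v\,|\,\hat\mu)\,.
\]
By the chain rule, $H_i(t)$ is the expected relative entropy with respect to $p_i$ of the conditional law of $X_{t,i}$ given all other variables. Similarly, $H_v(t)$ is the expected relative entropy with respect to $\N$ of the conditional law of $V_t$ given $(X_t,Y_t)$.

\subsection{Entropy dissipation}

\begin{lemm}\label{lem:dissipation}
Let $\mathcal D(s)=\gamma H_v(s)+\sum_i\sqrt{L_i}\,H_i(s)$. Then $\int_0^t\mathcal D(s)\diff s\le H(0)-H(t)$ for all $t\ge0$.
\end{lemm}
\begin{proof}
Let $\beta=\gamma+\sum_i\sqrt{L_i}$ and $t_0<t_1$. Conditioning on the last Gibbs update or refreshment gives
\[
\eta_{t_1}=e^{-\beta(t_1-t_0)}\eta_{t_0}\hat P^0_{t_1-t_0}+\int_{t_0}^{t_1}e^{-\beta(t_1-s)}\,\eta_s\Big(\gamma\Pi_v+\sum_i\sqrt{L_i}\,\Pi_i\Big)\hat P^0_{t_1-s}\diff s\,.
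\]
Relative entropy is convex, and by Lemma~\ref{lem:invariance} it does not increase under $\hat P^0$ or $\hat P$. Hence
\begin{align*}
H(t_1)&\le e^{-\beta(t_1-t_0)}H(t_0)+\int_{t_0}^{t_1}e^{-\beta(t_1-s)}\big(\beta H(s)-\mathcal D(s)\big)\diff s\\
&\le H(t_0)-e^{-\beta(t_1-t_0)}\int_{t_0}^{t_1}\mathcal D(s)\diff s\,.
\end{align*}
Now sum over a partition of $[0,t]$ and let its mesh tend to zero.
\end{proof}

\subsection{The force as an approximate subgradient}

The pair $(Y_t,V_t)$ moves like a Hamiltonian system for $\Phi$, except that the force $\nabla\Phi(y)=\int\nabla U\diff\mu_y$ is replaced by $\nabla U(X_t)$. A bound on the Euclidean norm of the error would ignore the cancellation described in the introduction. We show instead that the mean force is an approximate subgradient of $\Phi$, in the spirit of the inexact oracles of \cite{DGN}.

For $y\in\R^d$ and a probability measure $\rho$ on $\R^d$, let $\rho_i$ denote the conditional law of $x_i$ given the other coordinates, and let
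\[
D_y(\rho)=\sum_i\int H(\rho_i\,|\,p_i)\diff\rho\,.
\]

\begin{lemm}[Approximate subgradient inequality]\label{lem:subgradient}
Let $y,b\in\R^d$, and let $\rho$ be a probability measure with a bounded density with respect to $\mu_y$. Then
\[
\Phi(y+b)\ge\Phi(y)+b\cdot\int\nabla U\diff\rho-K|b|^2+H(\rho\,|\,\mu_y)-4D_y(\rho)\,.
\]
\end{lemm}

For convex $U$, the error term does not depend on $b$. For $b=0$, the lemma reduces to an approximate tensorisation inequality of the type proved in \cite{ALZ}.

\begin{proof}
We identify measures with their Lebesgue densities. Let $S$ be the Knothe--Rosenblatt map from $\rho$ to the probability density
\[
\tilde\rho(x)=\mu_{y+b}(x+b)=\exp\big(\Phi(y+b)-U(x+b)-\tfrac12|x-y|_L^2\big)\,.
\]
Its component $S_i$ depends only on $x_1,\dots,x_i$. As a function of $x_i$, it is the composition of an absolutely continuous distribution function with the inverse of a $C^1$ distribution function with positive derivative. In particular, $S_i$ is non-decreasing in $x_i$, and $\rho=\tilde\rho(S)\prod_i\partial_iS_i$ holds $\rho$-almost everywhere. The displacement $\delta(x)=S(x)-x$ belongs to $L^2(\rho)$, since $\rho$ and $\tilde\rho$ have Gaussian tails.

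By Assumption~\ref{ass:U}(i),
\[
U(S+b)\ge U(x)+\nabla U(x)\cdot(\delta+b)-K|b|^2-\tfrac14|\delta|_L^2\,.
\]
Expanding $|S-y|_L^2$ and using \eqref{eq:gi}, we obtain
\begin{equation}\label{eq:knothe}
\log\frac{\rho}{\mu_y}\le\Phi(y+b)-\Phi(y)-b\cdot\nabla U+K|b|^2+\sum_iJ_i\,,
\end{equation}
where $J_i=\log\partial_iS_i-g_i(x_i)\delta_i-\frac14L_i\delta_i^2$.

To bound $J_i$, we fix all coordinates except $x_i$ and consider the increasing map $M(x_i)=x_i+\delta_i/4$. It is defined on an interval of full $\rho_i$-measure, and $M'=\frac34+\frac14\partial_iS_i\ge(\partial_iS_i)^{1/4}$. By \eqref{eq:shift} with $h=-\delta_i/4$,
\[
p_i(M)\,M'\ge p_i\,e^{J_i/4}\,.
\]
Since $M$ is increasing, the integral of the left-hand side is at most one. Hence $\int e^{J_i/4}(p_i/\rho_i)\diff\rho\le1$, and Jensen's inequality yields
\[
\int J_i\diff\rho\le4\int H(\rho_i\,|\,p_i)\diff\rho\,.
\]
The claim follows by integrating \eqref{eq:knothe} with respect to $\rho$.
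\end{proof}

\subsection{A space-time entropy inequality}

Let $\theta$ be a random time that is independent of the process and has the density
\[
\omega(t)=\frac2T\sin^2\Big(\frac{\pi t}T\Big)=e^{-\chi(t)}\,,\qquad0<t<T\,.
\]
By the choice of $T$, we have $\chi'(t)=-\sqrt m\cot(\pi t/T)$, and therefore
\begin{equation}\label{eq:weight}
\chi''\ge\frac m2\,,\qquad\omega\le\frac2T\,,\qquad\omega\,(\chi'+\gamma)^2\le\frac2T(m+\gamma^2)\le\frac{4\lambda}T\,.
\end{equation}
Let $\sigma$ be the law of $Z=(\theta,Y_\theta)$, and let $\overline\nu=\omega\otimes\nu$. The density of $\overline\nu$ is proportional to $e^{-\overline\Phi}$, where $\overline\Phi(t,y)=\chi(t)+\Phi(y)$. For $v\in\R^d$ we write $\overline v=(1,v)\in\R^{d+1}$.

\begin{lemm}\label{lem:gauss}
Let $G$ be a symmetric positive definite $(d+1)\times(d+1)$ matrix, and let $\zeta$ be a probability measure on $\R^d$ with $H(\zeta\,|\,\N)<\infty$. Then
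\[
\int\overline v\cdot(I-G)\overline v\diff\zeta\le2H(\zeta\,|\,\N)-\log\det G\qquad\text{and}\qquad\Big|\int v\diff\zeta\Big|^2\le2H(\zeta\,|\,\N)\,.
\]
\end{lemm}
\begin{proof}
Let $\Sigma$ be the covariance matrix of $\zeta$. Gaussian measures maximise the entropy for a given covariance, so
\[
2H(\zeta\,|\,\N)\ge\int|v|^2\diff\zeta-d-\log\det\Sigma\,.
\]
Since $\tr\Sigma\ge d+\log\det\Sigma$, this gives the second claim. The matrix $M=\int\overline v\,\overline v^\top\diff\zeta$ satisfies $\tr M=1+\int|v|^2\diff\zeta$ and $\det M=\det\Sigma$. The first claim thus follows from $\tr(GM)\ge d+1+\log\det(GM)$.
\end{proof}

We denote the quadratic Wasserstein distance by $\W$.

\begin{theo}[Space-time entropy inequality]\label{thm:spacetime}
Suppose that $\eta$ has a bounded density with respect to $\hat\mu$. Then for every probability measure $\sigma'$ with a bounded density with respect to $\overline\nu$,
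\[
\int_0^TH(t)\,\omega(t)\diff t\le H(\sigma'\,|\,\overline\nu)+2\lambda\,\W(\sigma,\sigma')^2+\frac{10}{\gamma T}\big(H(0)-H(T)\big)\,.
\]
\end{theo}
\begin{proof}
If $\sigma'$ is conditioned on an increasing sequence of compact sets that exhausts $(0,T)\times\R^d$, then the right-hand side converges. We may therefore assume that $\sigma'$ has compact support in $(0,T)\times\R^d$. We write $(X,Y,V)$ for the state at time $\theta$, and we abbreviate
\[
\W=\W(\sigma,\sigma')\,,\qquad\Delta=\frac{H(0)-H(T)}{\gamma T}\,.
\]
By Lemma~\ref{lem:invariance}, the law of $(\theta,X,Y,V)$ has a bounded density with respect to $\omega\otimes\hat\mu$. In particular, $Y$, $V$, $\nabla U(X)$ and $\chi'(\theta)$ are square integrable. Lemma~\ref{lem:dissipation} and $\gamma\le\sqrt{L_i}$ give
\begin{equation}\label{eq:budget}
\frac1T\int_0^T\Big(H_v(t)+\sum_iH_i(t)\Big)\diff t\le\Delta\,.
\end{equation}

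\emph{Step 1: A virial identity.} Let $\xi=(\xi_0,\xi_1)\colon\R^{d+1}\to\R\times\R^d$ be smooth with bounded derivative. The function $\overline v\cdot\xi(t,y)$ does not depend on $x$, so it is not affected by the jumps of $X_t$. Hence
\[
\frac{\diff}{\diff t}\Ex\big[\overline V_t\cdot\xi\big]=\Ex\big[\overline V_t\cdot(D\xi)\overline V_t-\nabla U(X_t)\cdot\xi_1-\gamma V_t\cdot\xi_1\big]
\]
in the integrated sense, where $\xi$ is evaluated at $(t,Y_t)$. We multiply by $\omega$ and integrate by parts. Since $\omega(0)=\omega(T)=0$ and $\omega'=-\chi'\omega$, this yields
\begin{equation}\label{eq:virial}
\Ex\big[\chi'(\theta)\xi_0+\nabla U(X)\cdot\xi_1\big]=\Ex\big[\overline V\cdot(D\xi)\overline V\big]-\Ex\big[(\chi'(\theta)+\gamma)V\cdot\xi_1\big]\,,
\end{equation}
where $\xi$ is now evaluated at $Z$.

\emph{Step 2: Choice of the vector field.} Let $\nabla\varphi$ be the Brenier map from $\sigma$ to $\sigma'$. As $\sigma'$ has compact support, $\varphi$ can be taken convex and Lipschitz on all of $\R^{d+1}$. Let $G$ be the density of the absolutely continuous part of its distributional Hessian. By \cite[Theorem 4.4]{McCann}, $\sigma$-almost everywhere $G$ is positive definite and the Lebesgue densities satisfy $\sigma=\sigma'(\nabla\varphi)\det G$. Taking logarithms and expectations gives
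\begin{equation}\label{eq:MA}
H(\sigma\,|\,\overline\nu)-H(\sigma'\,|\,\overline\nu)=\Ex\big[\overline\Phi(Z)-\overline\Phi(\nabla\varphi(Z))+\log\det G(Z)\big]\,.
\end{equation}
All terms are integrable, since $\sigma$ and $\sigma'$ have bounded densities with respect to $\overline\nu$.

Let $\varphi_k$ be standard mollifications of $\varphi$. Then $\nabla\varphi_k\to\nabla\varphi$ boundedly and $0\preceq\nabla^2\varphi_k\to G$, both almost everywhere. We apply \eqref{eq:virial} to $z-\nabla\varphi_k(z)$ and use Fatou's lemma for the non-negative term $\overline V\cdot\nabla^2\varphi_k\overline V$. For $\xi(z)=z-\nabla\varphi(z)$, which satisfies $\Ex|\xi|^2=\W^2$, we obtain
\begin{equation}\label{eq:virial2}
\Ex\big[\chi'(\theta)\xi_0+\nabla U(X)\cdot\xi_1\big]\le\Ex\big[\overline V\cdot(I-G)\overline V\big]-\Ex\big[(\chi'(\theta)+\gamma)V\cdot\xi_1\big]\,.
\end{equation}

\emph{Step 3: Conditioning on $Z$.} Let $\rho_Z$ and $\zeta_Z$ be the conditional laws of $X$ and of $V$ given $Z$. Almost surely, $\rho_Z$ has a bounded density with respect to $\mu_Y$. Relative entropy is convex, $p_i$ does not depend on $v$, and $\N$ does not depend on $x$. Therefore
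\begin{equation}\label{eq:conditional}
\Ex\big[D_Y(\rho_Z)\,\big|\,\theta\big]\le\sum_iH_i(\theta)\,,\qquad\Ex\big[H(\zeta_Z\,|\,\N)\,\big|\,\theta\big]\le H_v(\theta)\,.
\end{equation}
By the convexity of $\chi$ and Lemma~\ref{lem:subgradient} with $b=-\xi_1(Z)$, the left-hand side of \eqref{eq:virial2} is at least
\[
\Ex\big[\overline\Phi(Z)-\overline\Phi(\nabla\varphi(Z))\big]-K\W^2+\Ex H(\rho_Z\,|\,\mu_Y)-4\sum_i\Ex H_i(\theta)\,.
\]
By Lemma~\ref{lem:gauss}, the first term on the right-hand side of \eqref{eq:virial2} is at most $2\Ex H_v(\theta)-\Ex\log\det G(Z)$. By the same lemma, the Cauchy--Schwarz inequality, \eqref{eq:weight} and \eqref{eq:budget}, the absolute value of the second term is at most
\[
\Big(2\int_0^T\omega\,(\chi'+\gamma)^2H_v\diff t\Big)^{1/2}\W\le\sqrt{8\lambda\Delta}\;\W\le2\Delta+\lambda\W^2\,.
\]
We insert these three bounds into \eqref{eq:virial2} and use \eqref{eq:MA} and $K\le\lambda$. This gives
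\[
H(\sigma\,|\,\overline\nu)+\Ex H(\rho_Z\,|\,\mu_Y)\le H(\sigma'\,|\,\overline\nu)+2\lambda\W^2+2\Delta+2\Ex H_v(\theta)+4\sum_i\Ex H_i(\theta)\,.
\]
Finally, the chain rule states that
\begin{equation}\label{eq:chain}
\int_0^TH(t)\,\omega(t)\diff t=H(\sigma\,|\,\overline\nu)+\Ex H(\rho_Z\,|\,\mu_Y)+\Ex H_v(\theta)\,,
\end{equation}
and $3\Ex H_v(\theta)+4\sum_i\Ex H_i(\theta)\le8\Delta$ by \eqref{eq:weight} and \eqref{eq:budget}.
\end{proof}

\subsection{Contractivity of the lifted Gibbs sampler}

\begin{theo}[Ballistic convergence]\label{thm:main}
Suppose that Assumption~\ref{ass:U} holds, and let
\[
\varrho=\frac{m}{107\sqrt{\max(m,K)}}\,.
\]
\begin{enumerate}[(i)]
\item If $\mu$ satisfies \eqref{eq:LSI}, then for all $t\ge0$ and all $\eta$ of finite relative entropy,
\[
H(\eta\hat P_t\,|\,\hat\mu)\le e^{-\varrho(t-T)}H(\eta\,|\,\hat\mu)\,.
\]
\item Without assuming \eqref{eq:LSI}, for all $t\ge0$ and all $f\in L^2(\hat\mu)$ with mean zero,
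\[
\norm{\hat P_tf}_{L^2(\hat\mu)}^2\le e^{-\varrho(t-T)}\norm f_{L^2(\hat\mu)}^2\,.
\]
In particular, $t_\rel\le221\sqrt{\max(m,K)}/m$.
\end{enumerate}
\end{theo}
\begin{proof}
Let $(Q_\tau)_{\tau\ge0}$ be the reversible diffusion semigroup with Dirichlet form $\int|\nabla f|^2\diff\overline\nu$, and suppose that $\eta$ has a bounded density. Along the curve $\sigma_\tau=\sigma Q_\tau$, the relative entropy decreases at a rate given by the Fisher information, and the squared $\W$-speed is at most the Fisher information, see \cite{OV} and \cite[Lemma 6.1]{AGS}. Hence
\[
\W(\sigma,\sigma_\tau)^2\le\tau\big(H(\sigma\,|\,\overline\nu)-H(\sigma_\tau\,|\,\overline\nu)\big)\,.
\]
Let $\overline H=\int_0^TH\omega\diff t$. Theorem~\ref{thm:spacetime} with $\sigma'=\sigma_\tau$ and $\tau=1/(4\lambda)$ gives
\begin{equation}\label{eq:key}
\overline H\le\frac12H(\sigma\,|\,\overline\nu)+\frac12H(\sigma_\tau\,|\,\overline\nu)+\frac{10}{\gamma T}\big(H(0)-H(T)\big)\,.
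\end{equation}

(i) By \eqref{eq:weight} and tensorisation, $\overline\nu$ satisfies a logarithmic Sobolev inequality with constant $m/2$. Thus $H(\sigma_\tau\,|\,\overline\nu)\le e^{-m\tau}H(\sigma\,|\,\overline\nu)$. Since $e^{-s/4}<1-s/5$ for $0<s\le1$, we obtain
\begin{equation}\label{eq:gain}
H(\sigma_\tau\,|\,\overline\nu)\le\Big(1-\frac m{5\lambda}\Big)H(\sigma\,|\,\overline\nu)\,.
\end{equation}
Moreover, $H(\sigma\,|\,\overline\nu)\le\overline H$ by \eqref{eq:chain}, and $H$ is non-increasing. Therefore \eqref{eq:key} implies
\[
H(T)\le\overline H\le\frac{100\lambda}{m\gamma T}\big(H(0)-H(T)\big)\le16\sqrt{\frac\lambda m}\,\big(H(0)-H(T)\big)\,,
\]
and thus
\begin{equation}\label{eq:onestep}
H(T)\le\exp\Big({-\frac1{17}}\sqrt{\frac m\lambda}\Big)H(0)\le e^{-\varrho T}H(0)\,.
\end{equation}
Iteration and monotonicity prove the claim for bounded densities. The general case follows by truncating the density and using the lower semicontinuity of relative entropy.

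(ii) Let $f$ be bounded with mean zero, and let $\eta=(1+\eps f)\hat\mu$. The densities of $\eta_t$, $\sigma$ and $\sigma_\tau$ with respect to their reference measures all have the form $1+\eps u$ with $\norm u_\infty\le\norm f_\infty$. For such a density, the relative entropy is $(1+O(\eps))\,\eps^2\norm u_{L^2}^2/2$. Since $\overline\nu$ satisfies a Poincar\'e inequality with constant $m/2$, it follows that
\[
H(\sigma_\tau\,|\,\overline\nu)\le(1+O(\eps))\,e^{-m\tau}H(\sigma\,|\,\overline\nu)\,.
\]
Hence \eqref{eq:gain} and \eqref{eq:onestep} hold for small $\eps$. Letting $\eps\to0$ gives $\norm{\hat P_T^*f}^2\le e^{-\varrho T}\norm f^2$. The claim follows by density, duality and iteration, and $t_\rel\le T+2/\varrho$.
\end{proof}

\begin{rema}[Optimality as a second-order lift]
The proof uses the constant $m$ only through the bound $m\le\min_iL_i$ and the functional inequalities for $\nu$. In (ii), we may therefore take for $m$ the optimal Poincar\'e constant of $\nu$. For convex $U$, the second-order lift in Remark~\ref{rem:lift}(ii) is then $442$-optimal in the sense of \cite{EL}.
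\end{rema}

\section{Complexity of the lifted Gibbs sampler}\label{sec:cost}

\subsection{The number of coordinate updates}

The jumps of $x_i$ can be generated from samples of $p_i$ by thinning. Let $h=\sgn(v_i)/\sqrt{L_i}$. By \eqref{eq:shift} and the inequality $u_+\le e^{u-1}$,
\begin{equation}\label{eq:envelope}
q_i(s)\le\overline q_i(s):=\big(\sqrt{L_i}+|v_ig_i(x_i)|\big)\,p_i(s)+\sqrt{L_i}\,|v_i|\,p_i(s-h)\,.
\end{equation}
The total mass of $\overline q_i$ is explicit, and it is at most
\[
\Lambda_i=\sqrt{L_i}\,\big(2+v_i^2+g_i(x_i)^2/L_i\big)\,.
\]
An \emph{update} of the $i$-th coordinate is performed at rate $\Lambda_i$ and consists of the following. With probability $\Lambda_i^{-1}\int\overline q_i\diff s$, draw $s$ from the mixture proportional to $\overline q_i$, and accept it as the new value of $x_i$ with probability $q_i(s)/\overline q_i(s)$. This reproduces the rates \eqref{eq:rates} exactly. An update needs at most one sample from the one-dimensional density $p_i$, and a bounded number of evaluations of $U$ and $\partial_iU$ on the same line. No normalising constant has to be computed.

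\begin{theo}[Number of updates]\label{thm:updates}
Suppose that Assumption~\ref{ass:U} holds.
\begin{enumerate}[(i)]
\item For any initial law $\eta$ of finite relative entropy, the expected number of updates up to time $t$ is at most
\[
7t\sum_i\sqrt{L_i}+8\sqrt{L/\lambda}\;H(\eta\,|\,\hat\mu)\,.
\]
\item Assume \eqref{eq:LSI}, and let $x_0$ satisfy $U(x_0)\le\inf U+d$. Draw $X_0$ from $\bigotimes_i\N(x_{0,i},1/L_i)$, and draw $(Y_0,V_0)$ from its conditional law given $X_0$ under $\hat\mu$. For $\eps\in(0,1/2]$, let
\[
t_*=T+\frac1\varrho\log\frac{d\log(e^3\kappa)}{2\eps}\,.
\]
Then $H(\operatorname{Law}(X_{t_*})\,|\,\mu)\le\eps$, and the expected number of updates up to time $t_*$ is at most
\[
C\,d\,\sqrt\kappa\,\sqrt{\max(1,K/m)}\;\log(d\kappa/\eps)
\]
with a universal constant $C$.
\end{enumerate}
\end{theo}
\begin{proof}
(i) We use the inequality $\int f\diff\zeta\le H(\zeta\,|\,\zeta')+\log\int e^f\diff\zeta'$. Applied conditionally together with \eqref{eq:subgauss}, it gives
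\[
\Ex\big[g_i(X_{s,i})^2\big]/L_i\le8H_i(s)+4\log2\,.
\]
In the same way, $\Ex V_{s,i}^2\le4H(\operatorname{Law}(V_{s,i})\,|\,\N(0,1))+2\log2$. Since $\N$ is a product measure, the sum of these relative entropies over $i$ is at most $H_v(s)$. Therefore
\[
\sum_i\Ex\Lambda_i\le7\sum_i\sqrt{L_i}+4\sqrt L\,H_v(s)+8\sum_i\sqrt{L_i}\,H_i(s)\le7\sum_i\sqrt{L_i}+8\sqrt{L/\lambda}\;\mathcal D(s)
\]
at time $s$. The claim follows from Lemma~\ref{lem:dissipation}.

(ii) Adding the independent centred coordinates of $X_0-x_0$ one at a time shows that $\Ex U(X_0)\le U(x_0)+d/2$. The covariance of $\mu$ is at most $m^{-1}I_d$, so its differential entropy is at most $\frac d2\log(2\pi e/m)$. Hence $\log\int e^{-U}\diff x\le\frac d2\log(2\pi e/m)-\inf U$, and
\begin{equation}\label{eq:start}
H(\eta\,|\,\hat\mu)=H(\operatorname{Law}(X_0)\,|\,\mu)\le U(x_0)-\inf U+\frac d2+\frac12\sum_i\log\frac{L_i}m\le\frac d2\log(e^3\kappa)\,.
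\end{equation}
Now apply Theorem~\ref{thm:main}(i) and part (i), and note that $\sqrt{L/\lambda}\le\sqrt\kappa$.
\end{proof}

For convex $U$, the bound in (ii) matches the order $d\sqrt\kappa$ of Lemma~\ref{lem:lower} up to the logarithm. In stationarity, a relaxation time costs $O(\sum_i\sqrt{L_i/m})$ updates. This is the complexity of accelerated coordinate descent with optimal non-uniform sampling \cite{AQRY}.

\subsection{Running time}

Coordinate methods are useful when changing one coordinate is about $d$ times cheaper than evaluating a gradient. We consider the following class of such potentials. Real arithmetic, elementary functions, and uniform and Gaussian random variables have unit cost.

\begin{assu}\label{ass:structure}
There are integers $n\ge0$ and $r\ge1$ and a matrix $A\in\R^{n\times d}$ such that
\[
U(x)=U_0(x)+\sum_{a=1}^n\psi_a\big((Ax)_a\big)\,.
\]
The functions $\psi_a$ and $\psi_a'$ can be evaluated in time $O(1)$, and $\nabla U_0$ in time $O(rd)$. If one coordinate of $x$ is changed, then at most $r$ partial derivatives of $U_0$ change. Their increments and the increment of $U_0$ can be computed in time $O(r)$.
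\end{assu}

The individual terms need not be convex. Pair interactions on a graph of maximal degree $r-1$ are included in $U_0$, and likelihoods of generalised linear models in the sum. Evaluating a conditional density costs $O(n+r)$, and evaluating a gradient costs $O((n+r)d)$.

\begin{theo}[Running time]\label{thm:time}
Suppose that Assumptions~\ref{ass:U} and~\ref{ass:structure} and \eqref{eq:LSI} hold, and that a point $x_0$ with $U(x_0)\le\inf U+d$ is given. For $\eps\in(0,1/2]$, one can generate a sample whose law is within total variation distance $\eps$ of $\mu$ in expected time
\[
(n+r)\,d\,\sqrt\kappa\,\sqrt{\max(1,K/m)}\;\big(\log(2d\kappa/\eps)\big)^{O(1)}\,.
\]
\end{theo}

If $A$ is dense, then every jump changes all rates $\Lambda_i$, and we cannot afford to recompute them. We therefore store the state implicitly, as is done for accelerated coordinate descent in \cite{LeeSidford}, and select coordinates by a tree of random projections, a device known from interior point methods \cite{BLL}.

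\begin{proof}
We replace each $L_i$ by $L$ and rescale space so that $L=1$. We simulate the process from Theorem~\ref{thm:updates}(ii), with $\eps^2$ in place of $\eps$, up to time $t_*$. The notation $\tilde O$ hides powers of $\log(2d\kappa/\eps)$, so the claimed bound is $\tilde O((n+r)dt_*)$.

\emph{Step 1: Representation of the state.} Let
\[
u_i(t)=\big(1,\;V_{t,i},\;X_{t,i}-Y_{t,i},\;\partial_iU(X_t)\big)\in\R^4\,,\qquad u(t)=(u_1(t),\dots,u_d(t))\,.
\]
Between jumps and refreshments, $u(t)$ is a polynomial of degree at most two in $t$. Solving the equations of motion shows that
\begin{equation}\label{eq:lookahead}
\Lambda_i(t+s)\le7|u_i(t)|^2\qquad\text{for }0\le s\le1\,,
\end{equation}
provided that no jump or refreshment occurs in $(t,t+s]$.

Let $t_0$ be the time of the last refreshment, or zero if there was none. We store $X_t$, $AX_t$ and the vector $z=(z^0,z^1,z^2)\in\R^{3n}$ given by
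\[
z^0(t)=\big(\psi_a'((AX_t)_a)\big)_{a\le n}\,,\qquad z^1(t)=\int_{t_0}^tz^0\diff s\,,\qquad z^2(t)=\int_{t_0}^tz^1\diff s\,.
\]
Let $(Y^\circ,V^\circ)$ solve $\diff Y^\circ_t=V^\circ_t\diff t$ and $\diff V_t^\circ=-\nabla U_0(X_t)\diff t$, starting from $(Y_{t_0},V_{t_0})$. Then
\[
\nabla U(X_t)=\nabla U_0(X_t)+A^\top z^0(t)\,,\quad V_t=V_t^\circ-A^\top z^1(t)\,,\quad Y_t=Y_t^\circ-A^\top z^2(t)\,.
\]
Thus $u(t)=u^\circ(t)+Bz(t)$ with a fixed matrix $B$. Here $u^\circ$ is piecewise quadratic in $t$, and we store its coefficients, of which only $O(r)$ change at a jump of $X$. Advancing the time, performing a jump, and reading a single $u_i(t)$ each cost $O(n+r)$.

\emph{Step 2: Selection of a coordinate.} Arrange the coordinates as the leaves of a binary tree of depth at most $D=\lceil\log_2(2d)\rceil$. We identify a node with the set $I$ of leaves below it, and we write $u_I$ and $B_I$ for the corresponding entries and rows. For each node, draw a $k\times4|I|$ matrix $\Gamma_I$ with independent $\N(0,1/k)$ entries, where $k=\tilde O(1)$ is fixed below. We precompute the matrices $\Gamma_IB_I$ and maintain the coefficients of $\Gamma_Iu_I^\circ$. This costs $\tilde O((n+r)d)$ at the start and at each refreshment, and $\tilde O(r)$ per jump. Each number $N_I=|\Gamma_Iu_I(t)|^2$ can then be computed in time $\tilde O(n+1)$.

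Call the projections \emph{accurate} at time $t$ if $\big|N_I-|u_I(t)|^2\big|\le|u_I(t)|^2/(2D)$ for all $I$. Descend from the root, choosing each child with probability proportional to its value $N_I$. This yields a leaf $i$ together with its selection probability $P_i$. Let $N$ be the value at the root. If the projections are accurate, then
\[
P_i\ge\Big(\frac{2D-1}{2D+1}\Big)^D\frac{|u_i|^2}{|u|^2}\ge\frac{|u_i|^2}{3|u|^2}\,,\qquad\text{and hence}\qquad42NP_i\ge7|u_i|^2\,.
\]

One \emph{round} of the algorithm, starting at time $t$, is as follows. Draw $i$ as above and an exponential time $s$ with rate $42N$. If $t+1$, $t_*$ or the next refreshment time comes before $t+s$, move to the earliest of these times. Otherwise move to $t+s$, and update coordinate $i$ with probability $\Lambda_i(t+s)/(42NP_i)$. By \eqref{eq:lookahead}, this is an exact thinning procedure whenever the projections are accurate.

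\emph{Step 3: Accuracy of the projections.} Consider an idealised algorithm that uses the exact values $|u_I|^2$ in every round in which the projections are not accurate. Conditionally on the matrices $\Gamma_I$, its trajectory has the law of the lifted Gibbs sampler. Hence the trajectory is independent of these matrices. Between consecutive jumps or refreshments, each $u_I(t)$ stays in a subspace of dimension at most three. For a fixed such subspace and $k\ge CD^2$, the required bound fails somewhere on the subspace with probability at most $2e^{-ck/D^2}$ \cite[Theorem 4.6.1]{Vershynin}. There are fewer than $2d$ nodes, and by Theorem~\ref{thm:updates} the expected number of subspaces is polynomial in $d\kappa/\eps$. For a suitable $k=\tilde O(1)$, the projections are thus accurate on all of $[0,t_*]$ with probability at least $1-\eps$. On this event, the two algorithms agree.

\emph{Step 4: Sampling from $p_i$.} By \eqref{eq:gi}, the step $s\mapsto s-g_i(s)/2$ multiplies $|g_i(s)|$ by at most $5/8$. Starting from $x_i$, we find $s_0$ with $|g_i(s_0)|\le1$ in $O(\log(2+|g_i(x_i)|))$ steps. Rejection sampling with the Gaussian envelope
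\[
p_i(s)\le p_i(s_0)\exp\big({-g_i(s_0)}(s-s_0)-\tfrac38(s-s_0)^2\big)
\]
then has acceptance probability at least $\sqrt{3/8}\,e^{-5/12}>1/3$.

Let $E$ be the event that $|g_i(x_i)|>M$ at some update of some coordinate $i$ before time $t_*$. For the stationary process, \eqref{eq:subgauss} and the Cauchy--Schwarz inequality give $\mathbb P_{\hat\mu}(E)\le Cdt_*e^{-M^2/16}$. The path laws $\mathbb P_\eta$ and $\mathbb P_{\hat\mu}$, including the update times, have relative entropy $H(\eta\,|\,\hat\mu)$. Therefore
\[
\mathbb P_\eta(E)\le\frac{H(\eta\,|\,\hat\mu)+\log2}{\log(1/\mathbb P_{\hat\mu}(E))}\le\eps
\]
for some $M$ that is polynomial in $d\kappa/\eps$. Until $E$ occurs, a round has expected cost $\tilde O(n+r)$, not counting refreshments.

\emph{Step 5: Total cost.} By \eqref{eq:gi}, $|u|^2\le2\sum_i\Lambda_i+3|X_t-Y_t|^2$. Since $x-y$ has law $\N$ under $\hat\mu$, we have $\Ex|X_t-Y_t|^2\le4H(\eta\,|\,\hat\mu)+2d$. By Theorem~\ref{thm:updates} and \eqref{eq:start}, the expected number of rounds of the idealised algorithm is thus at most
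\[
1+t_*+\gamma t_*+63\int_0^{t_*}\Ex|u(t)|^2\diff t=\tilde O(dt_*)\,.
\]
The expected number of refreshments is $\gamma t_*\le t_*$. Hence the expected cost incurred before the projections fail or $E$ occurs is bounded by some $\mathcal C=\tilde O((n+r)dt_*)$. We stop the algorithm after $\mathcal C/\eps$ operations. Its expected cost is then at most $3\mathcal C$, and it returns $X_{t_*}$ with probability at least $1-3\eps$. By Pinsker's inequality, the total variation error is at most $4\eps$. It remains to replace $\eps$ by $\eps/4$.
\end{proof}

\begin{exam}[Logistic regression]
For $n\ge1$ observations and a Gaussian prior,
\[
U(x)=\sum_{a=1}^n\log\big(1+e^{-(Ax)_a}\big)+\frac m2|x|^2\,,\qquad\kappa=1+\frac1{4m}\max_i|Ae_i|^2\,.
\]
Accelerated coordinate descent \cite{LeeSidford} finds a suitable $x_0$, and Theorem~\ref{thm:time} then produces a sample from the posterior distribution. Up to logarithmic factors, both steps take time $nd\sqrt\kappa$. The bound of \cite{ALZ} for the Gibbs sampler corresponds to $nd\kappa$.
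\end{exam}

\begin{rema}[Limitations]
Theorems~\ref{thm:main} and~\ref{thm:updates} need no structure beyond Assumption~\ref{ass:U} and \eqref{eq:LSI}. However, the velocity depends on the whole gradient at every position that is visited, so the cost of an update does depend on the structure of $U$. We do not know whether $d\sqrt\kappa$ evaluations of partial derivatives suffice, up to logarithmic factors, for an arbitrary black-box potential. The analysis of the Gibbs sampler in \cite{ALZ} also allows non-smooth separable terms in the potential, which are not covered here.
\end{rema}

\end{document}
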